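\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\m}{\mathcal M}
\newcommand{\ve}{\varepsilon}
\newcommand{\tQ}{\widetilde Q}

\begin{document}

\title{Counting polynomial Morse functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold's version of Hilbert's sixteenth problem asks how many types of Morse functions are realized by polynomials of degree $d$. We find the answer up to an exponential factor, on every compact connected real algebraic manifold of dimension at least two and on $\bR^n$. It is $D!\,e^{O(D)}$, where $D$ is the dimension of the space of polynomial functions of degree at most $d$. In Arnold's case of the plane, the number of polynomial types is, to this precision, the square root of the number of smooth types with the same number of critical points. We also find the exponential growth constant, and the exponent of the next term, for the number of Nicolaescu's topological classes of Morse functions on $S^2$. This answers a question of Carroll and Galvin.
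\end{abstract}

\maketitle
\tableofcontents

\section{The main problem}

A Morse function on a manifold $X$ is \emph{excellent} if it takes different values at different critical points. Two such functions $f,f'$ are \emph{geometrically equivalent} if $f'=\ell\circ f\circ r$, where $\ell$ is an increasing diffeomorphism of $\bR$ and $r$ is a diffeomorphism of $X$, preserving the orientation if $X$ is orientable.

Let $g(k)$ be the number of geometric classes on $S^2$ with $k$ saddles, and hence with $2k+2$ critical points. Arnold \cite{A2} introduced these numbers. Nicolaescu found their generating function \cite{N1} and proved in \cite{N2} that
\begin{equation}\label{eq:g}
\log g(k)=2k\log k+O(k).
\end{equation}
Dhakal, Epstein, Lundberg and Mireles-James \cite{DELM} have recently obtained the precise asymptotics of $g(k)$.

The question behind this count is Hilbert's sixteenth problem, posed for a whole function instead of one of its level sets \cite{A2,A4}: \emph{how many of the classes contain a polynomial of a given degree?} We study it in the following setting.

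By an \emph{algebraic manifold} of dimension $n$ we mean a nonempty compact set $X\subset\bR^p$ which is a union of connected components of $Y\cap\bR^p$, where $Y\subset\bC^p$ is a variety of pure dimension $n$, defined over $\bR$ and nonsingular along $X$. If $X$ is connected we can take $Y$ irreducible. Then $X$ is Zariski dense in $Y$, and we set $\deg X:=\deg Y$. We also allow $X=\bR^n$, with $\deg X=1$. Let $V_d$ be the space of restrictions to $X$ of real polynomials of degree $\le d$. For connected $X$, the Hilbert polynomial of $Y$ gives
\begin{equation}\label{eq:D}
D:=\dim V_d=\frac{\deg X}{n!}\,d^n+O(d^{n-1}).
\end{equation}
Let $\m_d\subset V_d$ be the open set of excellent Morse functions. When $X=\bR^n$ we define $\m_d$ only for even $d$, and we require in addition that the homogeneous part of degree $d$ be positive definite. The connected components of $\m_d$ are called \emph{chambers}. Put
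\[
P_X(d):=\#\{\text{geometric classes meeting }\m_d\},\qquad
R_X(d):=\#\{\text{chambers}\}.
\]

On the line the algebraic problem is the same as the smooth one. By a theorem of Davis \cite{Da}, every up-down sequence of $d-1$ real numbers is the sequence of critical values of a polynomial of degree $d$. The classes are therefore Arnold's snakes \cite{A1}, and there are $d!\,e^{O(d)}$ of them.

In the plane a polynomial has about $d^2/2$ coefficients, but it can have $(d-1)^2$ critical points. Let $P^{\max}(d)$ count the classes in $\m_d$ with this many real critical points. Adding a maximum at infinity turns each of them into a class on $S^2$ with $d(d-2)/2$ saddles. For $d=4$, Arnold \cite{A5} showed that at most $426$ of the $g(4)=17746$ classes arise in this way. Vassiliev \cite{Va} has since enumerated the isotopy classes of quartics with nine real critical points and distinct critical values. Arnold also studied trigonometric polynomials on the torus \cite{A3}.

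Much less is known for large $d$. For a single level curve, Orevkov and Kharlamov \cite{OK} proved that the logarithm of the number of isotopy types has order $d^2$. For functions, general estimates of semialgebraic geometry, such as those of \cite{BV,GVZ}, lead to upper bounds of the form $\exp O(D\log D)$. We know of no earlier asymptotic formula for $\log P_X(d)$ when $n\ge2$.

\section{The main results}

Throughout Sections 2--7, $X$ is a connected algebraic manifold or $\bR^n$, and $n\ge2$. Implied constants depend only on $X$. Our main result, Theorem \ref{th:main}, states that
\[
C^{-D}\,D!\;\le\; P_X(d)\;\le\; R_X(d)\;\le\; C^{D}\,D!
\]
for a constant $C=C(X)$ and all large $d$. Thus both $\log P_X(d)$ and $\log R_X(d)$ equal
\[
\frac{\deg X}{(n-1)!}\;d^n\log d+O(d^n).
\]
The leading term depends only on the dimension and the degree, and not on the topology of $X$. In Arnold's case we prove in Theorem \ref{th:plane} that
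\[
P^{\max}(d)=g(k)^{1/2}\,e^{O(d^2)},\qquad k=d(d-2)/2 .
\]
So the proportion of smooth classes that are polynomial is $\exp(-d^2\log d+O(d^2))$. We do not determine the exponential factors in these formulas.

Sections 3 and 4 contain the upper bound. We maximize in each chamber a measure of the distance to the walls. The maximum is held in place by at most $D+1$ witnesses, each of which is a pair of points of $X$. B\'ezout's theorem counts ordered lists of witnesses, and dividing by the number of orderings gives the right exponent. Counting components by critical points is classical, and our Proposition \ref{pr:count} is an analogue of Warren's bound \cite{Wa} for a continuous family of inequalities. The optimality condition we use is due to John \cite{Jo}. The symmetry of fibered products was exploited for related bounds by Basu and Riener \cite{BR}.

In Section 5 we show that if a polynomial has many extrema on a few levels, and their values can be moved independently, then reordering them produces many classes. In Section 6 we construct such polynomials. We glue Chebyshev-type blocks by Viro's method \cite{Vi}, and move the result to $X$ by the rescaling familiar from the theory of Okounkov bodies \cite{Ok,Ka}. The two bounds are combined in Section 7.

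Section 8 is independent of the rest. It concerns the count left open in \cite{N1}, namely the number $T(k)$ of \emph{topological} classes on $S^2$ with $k$ saddles. Carroll and Galvin \cite{CG} showed that the limit points of $T(k)^{1/k}/k$ lie in $[2/e,4/e]$, and asked whether the limit exists and what it is. Theorem \ref{th:top} gives
\[
T(k)=(2k-1)!!\,\exp\bigl(k^{2/3+o(1)}\bigr),
\]
so the limit exists and equals $2/e$.

\section{The anatomy of a chamber}

We first recall the standard reason why $P_X(d)\le R_X(d)$.

\begin{lemma}\label{le:stable}
Functions in the same chamber are geometrically equivalent.
\end{lemma}

\begin{proof}
Let $f_t$, $0\le t\le1$, be a smooth path in $\m_d$. The critical values of $f_t$ are distinct, so there is a smooth family of functions $\eta_t$ on $\bR$, supported in a fixed compact set, such that $\eta_t\circ f_t-\dot f_t$ vanishes at the critical points of $f_t$. These points are nondegenerate, so $\eta_t\circ f_t-\dot f_t=\zeta_tf_t$ for a smooth family of vector fields $\zeta_t$. The flows $r_t$ of $\zeta_t$ and $\ell_t$ of $\eta_t$ satisfy $f_t\circ r_t=\ell_t\circ f_0$. If $X=\bR^n$, the flow $r_t$ exists for all $t$ because $f_t$ stays bounded along its trajectories, while $f_t(x)\to\infty$ as $|x|\to\infty$, uniformly in $t$.
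\end{proof}

On any algebraic manifold there are finitely many real polynomial vector fields $\xi_1,\xi_2,\dots$ that are tangent to it and span each tangent space. To obtain them, let $c$ be the codimension and fix real generators of the ideal of the complex variety. For each choice of $c$ generators and $c+1$ coordinates, form the determinant whose first row is $(\partial_{i_0},\dots,\partial_{i_c})$ and whose other rows are the corresponding partial derivatives of the generators. On $\bR^n$ we use the coordinate fields.

Identify $V_d$ with $\bR^D$ by choosing a basis, represented by polynomials of degree $\le d$, and write $f_a$ for the function with coordinates $a$. For an algebraic manifold $Z$ and a real polynomial $Q(a,z)$, define the open set
\[
\Omega(Q):=\{a\in\bR^D:\ Q(a,z)>0\ \text{ for all } z\in Z\}.
\]

\begin{proposition}\label{pr:walls}
There are an algebraic manifold $Z$ of dimension $2n$ and a constant $C$, depending only on $X$, with the following property. For every finite set $F\subset\m_d$ there is a polynomial $Q$, of degree $\le2n$ in $a$ and $\le Cd$ in $z$, such that $\Omega(Q)$ is bounded and $F\subset\Omega(Q)\subset\m_d$.
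\end{proposition}

\begin{proof}
Assume first that $X$ is compact. Let $G(a,x)=\sum_i(\xi_if_a(x))^2$, and let $J(a,x)$ be the sum of the squares of the $n\times n$ minors of the matrix $(\xi_i\xi_jf_a(x))$. At a critical point this matrix has the same rank as the Hessian. Hence $f_a$ is a Morse function exactly when $G+J>0$ on $X$. We impose, for all $x,y\in X$, the inequalities
\begin{gather}
A-|a|^2>0,\qquad G(a,x)+J(a,x)-\ve>0,\label{eq:w1}\\
G(a,x)+G(a,y)+\bigl(f_a(x)-f_a(y)\bigr)^2+\ve'\bigl(\eta^2-|x-y|^2\bigr)>0.\label{eq:w2}
\end{gather}
The positive constants are chosen in the following order.

Choose $A,\ve$ so that (\ref{eq:w1}) holds on $F$. The nonstrict form of (\ref{eq:w1}) defines a compact set of Morse functions. There is therefore an $\eta$ such that distinct critical points of any one of them are more than $\eta$ apart, since otherwise a limit function would have a degenerate critical point.

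For $a\in F$, the sum of the first three terms of (\ref{eq:w2}) is positive on the compact set $\{|x-y|\ge\eta\}$, because $f_a$ is excellent. Choose $\ve'$ so small that (\ref{eq:w2}) holds there. It holds automatically where $|x-y|<\eta$. Thus all the inequalities hold on $F$.

Conversely, suppose that $a$ satisfies them. Then $f_a$ is a Morse function. If $x\ne y$ are critical points, the first two terms of (\ref{eq:w2}) vanish and the last is negative. So $f_a(x)\ne f_a(y)$, and $f_a\in\m_d$.

Now let $X=\bR^n$, and write $\mathcal Ef(x)=x\cdot\nabla f(x)$. Choose $\rho>0$ so that $\mathcal Ef(x)>0$ for $f\in F$ and $|x|\ge\rho$. Impose (\ref{eq:w1}) and (\ref{eq:w2}) for $x,y$ in the closed ball of radius $\rho$, and add the inequality
\begin{equation}\label{eq:w3}
s^d\,\mathcal Ef_a(\rho\theta/s)>0,\qquad \theta\in S^{n-1},\quad 0\le s\le1 .
\end{equation}
Its left side is a polynomial. The inequality implies that the part of degree $d$ is positive definite and that all critical points lie in the ball, so the preceding argument applies. We parametrize the pairs $(x,y)$ by $S^n\times S^n$, using a linear map of $S^n$ onto the ball. We parametrize $(\theta,s)$ by $S^{n-1}\times S^{n+1}$, taking for $s$ the square of a coordinate.

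In both cases we have at most four conditions of the form ``$Q_j(a,\cdot)>0$ on $Z_j$'', where the $Z_j$ are fixed algebraic manifolds of dimension $2n$. Place them in a common Euclidean space and put $Z=\bigcup_jZ_j\times\{j\}$. Lagrange interpolation in the last coordinate combines the $Q_j$ into one polynomial $Q$.
\end{proof}

\section{Counting chambers}

\begin{proposition}\label{pr:count}
Let $Z\subset\bR^p$ be an algebraic manifold of dimension $m$ and let $q\ge1$. There is a constant $C=C(Z,q)$ such that the following holds for all $D,\delta\ge1$. If $Q(a,z)$ has degree $\le q$ in $a\in\bR^D$ and degree $\le\delta$ in $z$, then $\Omega(Q)$ has at most
\[
C^{D+1}\Bigl(1+\frac{\delta^m}{D+1}\Bigr)^{D+1}
\]
bounded connected components.
\end{proposition}

\begin{proof}
Let $U_1,\dots,U_M$ be distinct bounded components.

\smallskip\noindent\emph{Step 1. Witnesses.} Consider perturbations
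\[
\tQ(a,z)=Q(a,z)+\langle v,a\rangle+u(z),\qquad v\in\bR^D,\quad\deg u\le2\delta+1,
\]
and put $\varphi(a)=\min_{z\in Z}\tQ(a,z)$. For $(v,u)=0$ this function is positive on $U_j$ and zero on $\partial U_j$. Hence for all small $(v,u)$ it has a local maximum in each $U_j$.

Let $a$ be a local maximum, $\tau=\varphi(a)$, and $Z_a=\{z\in Z:\tQ(a,z)=\tau\}$. The origin lies in the convex hull of the compact set $\{\nabla_a\tQ(a,z):z\in Z_a\}$. Otherwise some vector would have positive inner product with all these gradients, and $\varphi$ would increase in its direction.

Write the origin as a convex combination with as few terms as possible. We obtain points $z_1,\dots,z_k\in Z_a$ and numbers $\lambda_i>0$ such that
\begin{equation}\label{eq:sys}
\begin{gathered}
\sum_i\lambda_i=1,\qquad\sum_i\lambda_i\nabla_a\tQ(a,z_i)=0,\\
\tQ(a,z_i)=\tau,\qquad d_Z\tQ(a,z_i)=0\qquad(1\le i\le k).
\end{gathered}
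\end{equation}
Here $d_Z$ is the differential along $Z$, which vanishes because $z_i$ minimizes $\tQ(a,\cdot)$.

By minimality the vectors $(1,\nabla_a\tQ(a,z_i))$ are linearly independent, so $k\le D+1$. Their entries are polynomials of degree $\le\delta$ in $z_i$. It follows that $(z_1,\dots,z_k)$ belongs to the open set $Z^{(k)}\subset Z^k$ of tuples on which polynomials of degree $\le\delta$ can take arbitrary values.

\smallskip\noindent\emph{Step 2. Nondegeneracy.} The solutions $(a,\tau,\lambda,z)$ of (\ref{eq:sys}) in $\bR^{D+1}\times\bR^k\times Z^{(k)}$ are the zeros of a section of a vector bundle with fiber
\[
\bR\oplus\bR^D\oplus\Bigl(\bigoplus_{i=1}^k(\bR\oplus T^*_{z_i}Z)\Bigr).
\]
The rank of the bundle equals the dimension of the base. We claim that the section is transverse to zero when $(v,u)$ is included among the variables.

Let $L_i$ have degree $\le\delta$, with $L_i(z_i)=1$ and $L_i(z_j)=0$ for $j\ne i$. The product of $L_i^2$ and an affine function has an arbitrary $1$-jet at $z_i$, and zero $1$-jet at the other points. So variations of $u$ fill the third summand and leave the first two unchanged. Since $\sum\lambda_i=1$, variations of $v$ fill the second summand, and they leave the first unchanged. A variation of $\lambda_1$ changes the first. This proves the claim.

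By Sard's theorem we can fix a small $(v,u)$ for which all these solutions are nondegenerate, for every $k\le D+1$. Choose one solution as in Step 1 for each $U_j$, and let $M_k$ be the number of chosen solutions that have $k$ witnesses.

\smallskip\noindent\emph{Step 3. B\'ezout's theorem.} Let $Y$ be the complex variety of $Z$ and $\kappa$ its degree. Let $\widehat Y\subset\bC^{p+1}$ be the affine cone over the projective closure of $Y$. Replace $d_Z\tQ=0$ by the equations $\xi_b\tQ=0$, where the $\xi_b$ are spanning polynomial vector fields on $Z$. There is an integer $\Delta$, with $1\le\Delta\le C(Z)\delta$, that bounds the degrees in $z$ of $\tQ$ and of all $\xi_b\tQ$.

We absorb the multipliers into the points. For $y_i=(t_i,y_i')\in\widehat Y$ with $t_i\ne0$, put
\begin{equation}\label{eq:sub}
\lambda_i=t_i^{\Delta},\qquad z_i=y_i'/t_i .
\end{equation}
Multiply the equations for $z_i$ in the second line of (\ref{eq:sys}) by $t_i^\Delta$. We get a polynomial system on $\bC^{D+1}\times\widehat Y^k$. Each equation has degree $\le q$ in $(a,\tau)$ and total degree $\le\Delta$ in $(y_1,\dots,y_k)$.

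A nondegenerate real solution of (\ref{eq:sys}) is isolated among the complex solutions, because $Y$ is nonsingular along $Z$ and the linearized system stays injective after complexification. Its $k$ distinct witnesses can be ordered in $k!$ ways. Moreover (\ref{eq:sub}) is an unramified covering of degree $\Delta^k$ over the set where all $\lambda_i\ne0$. Hence the new system has at least $M_k\,k!\,\Delta^k$ isolated solutions.

The cone $\widehat Y^k$ has pure dimension $(m+1)k$ and degree $\kappa^k$. Take the closure of $\bC^{D+1}\times\widehat Y^k$ in $\bP^{D+1}\times\bP^{(p+1)k}$ and embed it by the forms of bidegree $(q,\Delta)$. The image has degree
\[
\binom{D+1+(m+1)k}{D+1}\,q^{D+1}\,\Delta^{(m+1)k}\,\kappa^k ,
\]
and our equations become linear. The number of irreducible components of any linear section of a pure-dimensional projective variety is at most the degree of the variety \cite[Example 12.3.1]{Fu}. Therefore
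\[
M_k\le(2^{m+2}q)^{D+1}\,\frac{B^k}{k!},\qquad B:=\kappa\Delta^m .
\]
Finally, with $N=D+1$,
\[
\sum_{k\le N}\frac{B^k}{k!}\le\Bigl(1+\frac BN\Bigr)^N\sum_{k\le N}\frac{N^k}{k!}\le e^N\Bigl(1+\frac BN\Bigr)^N.\qedhere
\]
\end{proof}

Apply Proposition \ref{pr:walls} to a finite set $F$ of functions from distinct chambers. They lie in distinct components of $\Omega(Q)$. Now use Proposition \ref{pr:count} with $m=q=2n$ and $\delta=O(d)$. By (\ref{eq:D}) we have $\delta^m=O(D^2)$, so $\#F\le(CD)^{D+1}$. This establishes the upper bound.

\begin{theorem}\label{th:upper}
$\log R_X(d)\le D\log D+O(D)$.\qed
\end{theorem}

\begin{remark}
Without the division by $k!$ the bound would be $2D\log D+O(D)$. In the plane this is the logarithm of the number of all smooth classes.
\end{remark}

\section{Reordering the extrema}

\begin{definition}
Let $W$ be a finite-dimensional space of smooth functions on a manifold. A \emph{$W$-free system} is a pair $(f,E)$, where $f$ is a smooth function and $E$ is a finite set of nondegenerate local extrema of $f$ such that the restriction map $W\to\bR^E$ is onto. Its \emph{weight} is
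\[
w(f,E):=\prod_{c\in f(E)}\bigl(\#(E\cap f^{-1}(c))\bigr)!\,.
\]
We write $w(W)$ for the largest weight of a $W$-free system with $f\in W$.
\end{definition}

Note that $\#E\le\dim W$, and that $w(W)\ge1$ since $E$ may be empty. In what follows, convergence of functions means $C^2$ convergence on compact sets.

\begin{lemma}\label{le:persist}
Let $x_1,\dots,x_K$ be nondegenerate local extrema of $f$, and let $u_1,\dots,u_K$ be smooth functions with $\det(u_i(x_j))\ne0$. Suppose that $f^t\to f$ and $u_i^t\to u_i$ near these points as $t\to0$. Then for small $t$ some function $f^t+\sum c_iu_i^t$ has nondegenerate local extrema $x_j^t$ close to $x_j$, at which it takes the values $f(x_j)$, and $\det(u_i^t(x_j^t))\ne0$.
\end{lemma}

\begin{proof}
Write $f_c=f+\sum c_iu_i$ and consider the equations $df_c(y_j)=0$, $f_c(y_j)=f(x_j)$ in the unknowns $c,y_1,\dots,y_K$. At $c=0$, $y_j=x_j$, the Jacobian is block triangular. Its diagonal blocks are the Hessians of $f$ and the matrix $(u_i(x_j))$. The solution is thus nondegenerate, and it survives any $C^1$-small change of the equations. The remaining requirements are open conditions.
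\end{proof}

\begin{proposition}\label{pr:shuffle}
Let $f\in V_d$, with positive definite part of degree $d$ if $X=\bR^n$. Suppose that $(f,E)$ is $V_{d-4}$-free and $K=\#E\ge3$. Then every neighborhood of $f$ in $V_d$ contains at least $2^{-K}w(f,E)$ pairwise inequivalent members of $\m_d$.
\end{proposition}

\begin{proof}
\emph{Step 1. Making the other critical points generic.} Choose small disjoint closed balls around the points $x_1,\dots,x_K$ of $E$, and let $X'$ be the complement of their union. Every $f'\in V_d$ close to $f$ has exactly one critical point $x_j'$ in the $j$-th ball. It is a nondegenerate extremum, and we call it \emph{marked}. The map $f'\mapsto(f'(x_j'))_j$ has the surjective differential $h\mapsto(h(x_j'))_j$. So the nearby functions with $f'(x_j')=f(x_j)$ for all $j$ form a manifold $S$. Its tangent space $T_{f'}S$ consists of the $h\in V_d$ that vanish at the marked points.

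We claim that elements of $T_{f'}S$ have arbitrary $1$-jets at any two distinct points $y,y'\in X'$. Take Lagrange polynomials $L_j\in V_{d-4}$ for the marked points. Consider $1-\sum L_j$ and all products of an $L_j$ with an affine function vanishing at $x_j'$. Their common zeros are exactly the marked points. Some linear combination $h\in V_{d-3}$ of them is therefore nonzero at both $y$ and $y'$. Now $hV_3\subset T_{f'}S$, and cubics have arbitrary $1$-jets at two points. The claim follows.

By the parametric transversality theorem, almost every $f_0\in S$ has the following properties: its critical points in $X'$ are nondegenerate, their values are distinct, and none of these values lies in $f(E)$. Fix such an $f_0$ close to $f$.

\smallskip\noindent\emph{Step 2. The perturbations.} Let $\sigma$ be a choice of a linear order on the marked points of each level. There are $w(f,E)$ such choices. Take $h_\sigma\in V_d$ whose values at the marked points of each level increase strictly in the order $\sigma$, and put $f_\sigma=f_0+\ve h_\sigma$. For small $\ve>0$ the critical points of $f_\sigma$ correspond to those of $f_0$, and the value corresponding to $x$ is $f_0(x)+\ve h_\sigma(x)+O(\ve^2)$. So $f_\sigma\in\m_d$. Its critical points are ordered by $f_0$, with ties broken by $\sigma$.

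An equivalence $f_{\sigma'}=\ell\circ f_\sigma\circ r$ induces a permutation $\pi$ of the critical points of $f_0$, which preserves indices and carries one total order to the other. Thus $\sigma$ and $\pi$ determine $\sigma'$. It remains to show that at most $2^K$ permutations $\pi$ can occur. Both total orders refine the order given by $f_0$, so $\pi$ preserves the values of $f_0$. In particular it fixes every unmarked point.

\smallskip\noindent\emph{Step 3. An invariant of a marked point.} Let $\theta>0$ be less than half of every gap between distinct critical values of $f_0$. For a critical value $b$, write $x\sim_by$ if the critical points $x,y$ lie in one component of $\{f_0\ge b-\theta\}$. If $\ve$ is small, $b-\theta$ remains a regular value along the segment from $f_0$ to $f_\sigma$. Hence $\{f_\sigma\ge b-\theta\}$ defines the same relation. (On $\bR^n$ these functions are uniformly proper, so Morse theory applies as usual.)

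The map $r$ sends $\{f_{\sigma'}\ge b-\theta\}$ onto a regular superlevel set of $f_\sigma$ that contains as many critical points as $\{f_\sigma\ge b-\theta\}$. No critical value of $f_\sigma$ separates these two superlevel sets. So $\pi$ preserves every relation $\sim_b$.

For a marked maximum $x$, let $\beta(x)$ be the largest $b$ such that $x\sim_by$ for some $y\ne x$. It exists because $X$ is connected, and $\beta(\pi x)=\beta(x)$. We have $b=\beta(x)<f_0(x)$, since a maximum starts a new component of the superlevel set. The component of $x$ in $\{f_0\ge b+\theta\}$ contains no other critical point, so it is a disk. A handle is attached to this disk as the level descends through $b$.

This handle does not come from a maximum, whose attaching sphere is empty. It does not come from a minimum either: the boundary of the disk is connected because $n\ge2$, so $X$ would be a sphere with only two critical points. Hence $b\notin f(E)$, and there is only one critical point on the level $b$. The attaching sphere of its handle has at most two components. Therefore at most two marked maxima have the same value of $\beta$.

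The same reasoning, with sublevel sets, applies to the marked minima. We conclude that $\pi$ preserves each block of a fixed partition of the marked points into blocks of size at most two. There are at most $2^K$ such permutations.
\end{proof}

\section{A recursive construction of free systems}

For a finite set $\Gamma\subset\bZ^n_{\ge0}$, let $W_\Gamma$ be the span of the monomials $x^\mu$, $\mu\in\Gamma$, regarded as functions on $\bR^n_{>0}$. Write $w(\Gamma)=w(W_\Gamma)$. The building blocks are cubes.

\begin{lemma}\label{le:cube}
If $\Gamma$ is a product of $n$ sets of $s$ consecutive nonnegative integers, then
\[
\log w(\Gamma)\ge s^n(n\log s-C),
\]
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
We may assume $s\ge3$. Consider the $s$ powers of $x_i$ allowed by $\Gamma$. By Descartes' rule, a nonzero combination of $j$ of them has at most $j-1$ positive zeros, counted with multiplicity. Approximate the last power by combinations of the others, uniformly on $[1,2]$. Let $\psi_i$ be the error of the best approximation, normalized to have supremum norm $1$.

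By Chebyshev's alternation theorem, $|\psi_i|=1$ at no fewer than $s$ points. Choose a set $E_i$ of $s-2$ such points in $(1,2)$. Each is a zero of odd order of $x_i\psi_i'$, which has at most $s-1$ positive zeros with multiplicity. So each is a simple zero, and $\psi_i\psi_i''<0$ on $E_i$.

Put $f=\prod\psi_i(x_i)$ and $E=\prod E_i$. At a point of $E$ we have $f=\pm1$ and $df=0$. The Hessian there is diagonal with entries $f\psi_i''/\psi_i$, all of one sign. The map $W_\Gamma\to\bR^E$ is onto, being a tensor product of surjective maps of Vandermonde type. So $(f,E)$ is a free system with $K=(s-2)^n$ points on at most two levels. Its weight is at least $2^{-K}K!$, and Stirling's formula finishes the proof.
\end{proof}

\begin{lemma}\label{le:glue}
If $\Gamma'$ and $\Gamma''$ lie on opposite sides of a hyperplane $\{\mu_i=c\}$, $c\notin\bZ$, then $w(\Gamma'\cup\Gamma'')\ge w(\Gamma')\,w(\Gamma'')$.
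\end{lemma}

\begin{proof}
Say $\mu_1<c$ on $\Gamma'$ and $\mu_1>c$ on $\Gamma''$. For $h'\in W_{\Gamma'}$, $h''\in W_{\Gamma''}$ and $t>0$, define
\[
h^t(x)=h'(x)+t^{-c}h''(tx_1,x_2,\dots,x_n).
\]
As $t\to0$,
\[
\bigl(h^t(x),\ t^ch^t(x_1/t,x_2,\dots,x_n)\bigr)\longrightarrow\bigl(h'(x),\,h''(x)\bigr).
\]
Regard each pair as a single function on two disjoint copies of $\bR^n_{>0}$. Apply Lemma \ref{le:persist} to optimal free systems for $\Gamma'$ and $\Gamma''$, one on each copy, and then undo the rescaling of the second copy. We obtain one function in $W_{\Gamma'\cup\Gamma''}$ that has both families of extrema. The evaluations at all these points are linearly independent on $W_{\Gamma'\cup\Gamma''}$, so in particular the points are distinct. Within each family, equal values remain equal.
\end{proof}

Put $\kappa=\deg X$, and for an integer $t\ge1$ let
\[
\Gamma_t:=\{\mu\in\bZ^n_{\ge0}:\ \mu_1+\dots+\mu_{n-1}+\mu_n/\kappa\le t\}.
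\]
Then $\#\Gamma_t=\kappa t^n/n!+O(t^{n-1})$.

\begin{lemma}\label{le:simplex}
$\log w(\Gamma_t)\ge n\,(\#\Gamma_t)\log t-O(t^n)$.
\end{lemma}

\begin{proof}
A dyadic cube of side $s=2^j$ is a product of sets $\{is,\dots,is+s-1\}$ with integers $i\ge0$. The maximal dyadic cubes contained in $\Gamma_t$ form a partition of $\Gamma_t$. We can reach this partition from one large dyadic cube by repeatedly bisecting, in each coordinate in turn, every cube that meets $\Gamma_t$ without being contained in it. Lemmas \ref{le:glue} and \ref{le:cube} therefore give
\[
\log w(\Gamma_t)\ge\sum_{\mu\in\Gamma_t}\bigl(n\log s(\mu)-C\bigr),
\]
where $s(\mu)$ is the side of the maximal cube containing $\mu$.

If $s(\mu)=s$, the dyadic cube of side $2s$ containing $\mu$ has a point outside $\Gamma_t$. Hence
\[
t-2ns<\mu_1+\dots+\mu_{n-1}+\mu_n/\kappa\le t,
\]
and there are $O(st^{n-1})$ such points $\mu$. Consequently
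\[
\sum_{\mu\in\Gamma_t}\log\frac t{s(\mu)}\le O(t^{n-1})\sum_{2^j\le t}2^j\log\frac t{2^j}=O(t^n).\qedhere
\]
\end{proof}

We now pass from monomials to functions on $X$.

\begin{lemma}\label{le:transfer}
There is an integer $c=c(X)\ge0$ such that $w(V_{t+c})\ge w(\Gamma_t)$ for all $t$.
\end{lemma}

\begin{proof}
For $X=\bR^n$ take $c=0$. Otherwise, by Bertini's theorem, $n-1$ affine functions from a Zariski dense open set of tuples cut out on $Y$ an irreducible curve $H$ of degree $\kappa$. The real tuples whose common zero set meets $X$ transversally at some point contain a nonempty Euclidean open set, so they are Zariski dense. Choose a real tuple $z_1,\dots,z_{n-1}$ with both properties, and let $x_0$ be a transverse point. Add a real affine function $z_n$ so that $z_1,\dots,z_n$ are analytic coordinates on $X$ centered at $x_0$. Then $z_n$ is a local coordinate on $H$.

Let $S_k$ be the set of orders of vanishing at $x_0$ of the nonzero restrictions to $H$ of real polynomials of degree $\le k$. It contains $0$, and $S_k\subset[0,\kappa k]$ by B\'ezout's theorem. Its cardinality is the dimension of the space of these restrictions, which is the Hilbert function of $H$. So $\#S_k\ge\kappa k+1-c$ for some $c$ independent of $k\ge0$. Every integer in $[0,\kappa k]$ thus has the form $i+j$ with $i\in S_k$ and $0\le j\le c$. Multiplying by $z_n^j$, we see that all these integers belong to $S_{k+c}$.

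Given $\mu\in\Gamma_t$, put $k=t-\mu_1-\dots-\mu_{n-1}$. Choose $h_\mu\in V_{k+c}$ whose restriction to $H$ is $z_n^{\mu_n}+O(z_n^{\mu_n+1})$. Near $x_0$,
\[
h_\mu=z_n^{\mu_n}+z_n^{\mu_n+1}b_n(z)+\sum_{i<n}z_ib_i(z)
\]
with analytic $b_i$. Let $u_\mu=z_1^{\mu_1}\cdots z_{n-1}^{\mu_{n-1}}h_\mu\in V_{t+c}$. Fix $L>\kappa t$ and substitute $z_i=\ve^Lx_i$ for $i<n$, and $z_n=\ve x_n$. As $\ve\to0$,
\[
\ve^{-L(\mu_1+\dots+\mu_{n-1})-\mu_n}\,u_\mu\longrightarrow x^\mu .
\]
By Lemma \ref{le:persist}, each free system in $W_{\Gamma_t}$ yields one of the same weight in the span of the $u_\mu$.
\end{proof}

\section{Counting polynomial classes}

Take $t=d-4-c$ in Lemmas \ref{le:simplex} and \ref{le:transfer}. In view of (\ref{eq:D}), we obtain a $V_{d-4}$-free system $(f,E)$ with $f\in V_{d-4}$ and
\[
\log w(f,E)\ge D\log D-O(D).
\]
If $X=\bR^n$, apply Lemma \ref{le:persist} to $f+\ve|x|^d$, with corrections from $V_{d-4}$. This makes the part of degree $d$ positive definite without changing the weight. For large $d$ we have $3\le\#E\le D$, so Proposition \ref{pr:shuffle} gives $\log P_X(d)\ge D\log D-O(D)$. Together with Lemma \ref{le:stable} and Theorem \ref{th:upper}, this proves our main result.

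\begin{theorem}\label{th:main}
Let $n\ge2$. Let $X$ be a connected algebraic manifold of dimension $n$, or let $X=\bR^n$ with $d$ even. There is a constant $C=C(X)$ such that for all large $d$, with $D=\dim V_d$,
\[
C^{-D}D!\le P_X(d)\le R_X(d)\le C^DD!\,.
\]
Equivalently, $\log P_X(d)$ and $\log R_X(d)$ both equal $\frac{\deg X}{(n-1)!}\,d^n\log d+O(d^n)$.\qed
\end{theorem}

In the plane the same growth is attained by polynomials whose critical points are all real.

\begin{theorem}\label{th:plane}
For even $d$ and $k=d(d-2)/2$,
\[
\log P^{\max}(d)=d^2\log d+O(d^2)=\tfrac12\log g(k)+O(d^2).
\]
\end{theorem}

\begin{proof}
The second equality follows from (\ref{eq:g}), and the upper bound in the first from Theorem \ref{th:main}. For the lower bound let $\psi$ be the Chebyshev polynomial, $\psi(\cos\theta)=\cos d\theta$, and put $f=\psi(x)+\psi(y)$. This function has $(d-1)^2$ nondegenerate critical points
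\[
\bigl(\cos(i\pi/d),\cos(j\pi/d)\bigr),\qquad 0<i,j<d.
\]
Those with $i\equiv j\bmod 2$ are extrema, with values $\pm2$.

We use the classical cubature argument to show that no nonzero $h\in V_{d-4}$ vanishes at all the extrema. If $h$ vanishes there, the trigonometric polynomial
\[
\bigl(h(\cos\theta,\cos\phi)\sin\theta\sin\phi\bigr)^2
\]
vanishes on the subgroup $\Lambda=\{(i\pi/d,j\pi/d):i\equiv j\bmod2\}$ of the torus. Its frequencies $(a,b)$ satisfy $|a|+|b|<2d$. The character of frequency $(a,b)$ is trivial on $\Lambda$ only if $a+b\equiv a-b\equiv0\bmod2d$, which in this range forces $a=b=0$. So the mean of this nonnegative function over the torus equals its mean over $\Lambda$, and $h=0$.

There is therefore a set $E$ of $K=\dim V_{d-4}=\binom{d-2}2$ extrema such that $(f,E)$ is $V_{d-4}$-free. Its weight is at least $2^{-K}K!$. All polynomials in $V_d$ near $f$ have $(d-1)^2$ real critical points, so Proposition \ref{pr:shuffle} gives $P^{\max}(d)\ge4^{-K}K!$ for $d\ge6$.
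\end{proof}

\begin{ex}
(a) On the round sphere $D=(d+1)^2$, so
\[
\log P_{S^2}(d)=2d^2\log d+O(d^2).
\]
Fix $0<\ve<1$. By (\ref{eq:g}), the proportion of classes with $\nu$ critical points that contain a polynomial with $D\le(1-\ve)\nu$ is at most $\exp(-\ve\nu\log\nu+O(\nu))$. So a typical Morse function on $S^2$ needs asymptotically at least one coefficient per critical point. B\'ezout's theorem allows about $2d^2$ critical points and would require only half as many coefficients.

(b) On the torus $S^1\times S^1\subset\bR^4$, which has degree $4$, the space $V_d$ consists of the trigonometric polynomials with frequencies $|a|+|b|\le d$. They realize $\exp(4d^2\log d+O(d^2))$ classes.
\end{ex}

\section{On the number of topological classes}

Two excellent Morse functions on $S^2$ are \emph{topologically equivalent} if their regular sublevel sets run through the same sequence of oriented diffeomorphism types. A sublevel set is encoded by the partition that lists the numbers of boundary circles of its components.

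By \cite{N1}, in the corrected form given in \cite{CG}, the number $T(k)$ of classes with $k$ saddles is the number of walks of length $2k+2$ on partitions that begin and end at $\emptyset$ and avoid it in between. The allowed moves are:
\begin{itemize}
\item[$\mathsf U$:] add a box to the Young diagram;
\item[$\mathsf D$:] remove a box;
\item[$\mathsf X$:] replace two parts $b\ge a\ge2$ by the single part $a+b-1$.
\end{itemize}

We use three known facts.
\begin{enumerate}
\item As operators on the span of all partitions, $\mathsf{DU}-\mathsf{UD}=1$ \cite{St}.
\item Give a Dyck path the weight $\prod t$, where $t$ runs over the heights reached by its up steps. The Dyck paths of length $2N$ have total weight $(2N-1)!!$; see \cite{CG}.
\item The $\mathsf U,\mathsf D$-walks of length $2M$ from $\emptyset$ to $\emptyset$ are in bijection with the perfect matchings of $\{1,\dots,2M\}$. The largest number of rows along a walk is the largest number of mutually crossing arcs of its matching \cite{CDDSY}.
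\end{enumerate}
The reduction to Dyck paths below, and the observation that $\mathsf X$-moves are rare, come from \cite{CG}. We replace the counts of available moves used there by norms of conjugated operators.

\begin{theorem}\label{th:top}
There are constants $c,C>0$ such that for all large $k$,
\[
c\,k^{2/3}\le\log\frac{T(k)}{(2k-1)!!}\le C\,k^{2/3}\log k .
\]
In particular $T(k)^{1/k}/k\to2/e$.
\end{theorem}

\begin{proof}
\emph{The upper bound.} Put
\[
N=k+1,\qquad x=N^{1/6},\qquad \omega(\lambda)=\prod_ix^{\min(\lambda_i,8)}.
\]
Give a move $\lambda\to\mu$ the weight $\omega(\mu)/\omega(\lambda)$, so that every closed walk has weight $1$. Each move changes the size of the partition by $\pm1$, and only sizes $t\le N$ occur. Let $A_t$ be the weighted matrix of moves from size $t-1$ to size $t$, and $B_t$ that of moves from size $t$ to size $t-1$. We estimate their Euclidean operator norms, using that the norm of a nonnegative matrix increases with its entries.

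The operators $\mathsf U$ and $\mathsf D$ are adjoint. By (1) and induction, both have norm $\sqrt t$ between sizes $t-1$ and $t$. Adding a box has weight $x$ in the first eight columns and weight $1$ elsewhere. The moves that add a box in a given column form a partially defined injection. Hence $\|A_t\|\le\sqrt t+8x$.

The $\mathsf D$-moves have weight $\le1$ and contribute at most $\sqrt t$ to $\|B_t\|$. For each of the $21$ pairs $2\le a\le b\le7$, the $\mathsf X$-moves form a partially defined injection of weight $\le1$.

An $\mathsf X$-move with $b\ge8$ has weight $x^{-\min(a,8)}$. For fixed $a$, such a move is determined by its source and the part $b$, and also by its target and the part $a+b-1$. A partition of size $\le N$ has at most $\sqrt{2N}$ distinct parts, so this bounds the number of such moves in each row and column of the matrix. Summing over $a\le N$, these moves contribute at most
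\[
\sqrt{2N}\,(6x^{-2}+Nx^{-8})\le10x.
\]
Thus $\|A_t\|$ and $\|B_t\|$ are both at most $\sqrt t+31x$, and
\[
\|A_t\|\,\|B_t\|\le(1+x^{-2})(t+h),\qquad h:=\lceil961x^4\rceil .
\]

Group the walks by their sequences of sizes, which are Dyck paths of length $2N$. This gives
\[
T(k)\le(1+x^{-2})^N\sum_{\text{paths}}\prod(t+h).
\]
Prefix $h$ up steps and append $h$ down steps to each path. By (2), the sum is at most
\[
(2N+2h-1)!!\le(2k-1)!!\,(2N+2h)^{h+1}.
\]
Both $Nx^{-2}$ and $h$ are $O(k^{2/3})$, and the upper bound follows.

\smallskip\noindent\emph{The lower bound.} Put
\[
L=\lceil3\sqrt k\,\rceil,\qquad j=\lfloor k^{2/3}/10\rfloor,\qquad M=k-2L-j,\qquad q=\lfloor M/4\rfloor .
\]
In a uniformly random matching of $2M$ points, the expected number of sets of $L$ mutually crossing arcs is
\[
\binom{2M}{2L}\frac{(2M-2L-1)!!}{(2M-1)!!}=\frac{1}{(2L-1)!!}\binom ML\le\frac{M^L}{(L!)^2}\le\Bigl(\frac{e^2}9\Bigr)^L .
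\]
By (3), for large $k$ at least $\frac12(2M-1)!!$ of the $\mathsf U,\mathsf D$-walks $\nu$ of length $2M$ from $\emptyset$ to $\emptyset$ never have more than $L$ rows. From each of them we build longer walks.

First create one part $1$, which stays idle, and then $L$ parts equal to $2$, in a fixed way. Run the walk $\nu$ on these $L$ parts, so that they become $\nu_1+2,\dots,\nu_L+2$. Make three changes along the way.
\begin{itemize}
\item After $j$ of the first $q$ steps of $\nu$, insert a move that creates a spare part $1$.
\item After $j$ of the next $q$ steps, insert a move that turns a spare $1$ into a $2$.
\item At least $M-2q\ge q$ of the later steps add a box. Perform $j$ of them as $\mathsf X$-moves $(b,2)\mapsto b+1$, each using one spare part.
\end{itemize}
At the end remove the $L$ parts $2$ in a fixed way, and then the idle part.

The resulting walk has length $2+4L+2j+2M=2k+2$ and avoids $\emptyset$ between its ends. It determines $\nu$, which is read off by deleting the first two columns, and it then determines all the choices made. For large $k$ we have $q\ge k/5$, so $(q/j)^3\ge8k$. Hence
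\[
T(k)\ge\frac12\,(2M-1)!!\,\binom qj^3\ge\frac12\,\frac{(2k-1)!!}{(2k)^{2L+j}}\,(8k)^j=\frac{(2k-1)!!\;4^j}{2\,(2k)^{2L}} .
\]
Since $L\log k=o(j)$, the lower bound follows.
\end{proof}

\end{document}
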